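\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\fq}{\mathbf F_q}
\newcommand{\ql}{\overline{\mathbf Q}_\ell}
\newcommand{\ba}{\mathbf A}
\newcommand{\bp}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kl}{\mathfrak l}
\newcommand{\km}{\mathfrak m}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\mathrm{Fr}}

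\title{\bf On the non-vanishing of class group twists\\ of automorphic $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the twists of a symplectic $L$-function over $\fq(t)$, for example that of a semistable elliptic curve, by the class group characters of an imaginary quadratic extension of large genus. For $q$ fixed and large in terms of the total rank, we prove the Conrey--Farmer--Keating--Rubinstein--Snaith conjecture for their mixed moments, with a power saving. We deduce that finitely many such $L$-functions simultaneously have the least possible order at the central point for a positive proportion of the characters. For a newform on $\mathrm{PGL}_2$ of squarefree conductor, this proportion tends to $1$ with the degree of the Hecke field over $\mathbf Q^{\rm ab}$. The proof is a microlocal analysis of certain perverse sheaves on the Jacobian.
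\end{abstract}

\tableofcontents

\section{Introduction}

Let $q$ be odd, let $D\in\fq[t]$ be squarefree of degree $2g+1\ge5$, and let $\pi:C\to\bp^1$ be the double cover with function field $\fq(t,\sqrt D)$. Let $\infty$ be the point at infinity of $C$ and $J$ its Jacobian. Then $J(\fq)$ is the ideal class group. We regard its characters $\chi$ as characters of the divisor group which are trivial on $\infty$, and we write $\langle\,\cdot\,\rangle$ for the average over them.

Call a $\ql$-sheaf $\cF$ on $\bp^1_{\fq}$ \emph{admissible} if it is a geometrically irreducible middle extension, pure of weight $0$, symplectically self-dual, with unipotent local monodromy at every point. A non-constant semistable elliptic curve defines such a sheaf. So does a cuspidal newform on $\mathrm{PGL}_2$ of squarefree conductor \cite{laf}. We always take $D$ prime to the finite singular points of the sheaves under consideration. The Rankin--Selberg $L$-function
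$$
L(u,\cF,\chi)=\prod_{\mathfrak p\in|C|}\det\big(1-\chi(\mathfrak p)(u/\sqrt q)^{\deg\mathfrak p}\,\Fr_{\mathfrak p}\mid\pi^*\cF\big)^{-1}
$$
is a real polynomial with central point $u=1$, and
\begin{equation}\label{fe}
L(u,\cF,\chi)=w\,u^M L(u^{-1},\cF,\chi),
\end{equation}
where the degree $M$ and the sign $w=\pm1$ do not depend on $\chi$. We say that $\chi$ is \emph{minimal} for $\cF$ if the order of vanishing at $u=1$ is $(1-w)/2$. In rank two, the leading coefficient for such $\chi$ is the one which occurs in the formulas of Waldspurger and Gross--Zagier.

There are two basic questions about this family as the discriminant grows. The first is to compute its moments. Over $\mathbf Q$, Duke, Friedlander and Iwaniec \cite{dfi} found the first two moments of the class group $L$-functions themselves. For the twists of a cusp form, the first moment is due to Michel and Venkatesh \cite{mv}, and that of the derivative to Templier \cite{tem}. Beyond it, there are the wide moments of Nordentoft \cite{nor}, in which the characters vary from one factor to the next, and the conditional upper bounds of Blomer and Brumley \cite{bb}. To our knowledge, even the second moment has not been evaluated, over $\mathbf Q$ or over a fixed $\fq(t)$.

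The recipe of \cite{cfkrs} predicts all the moments. Let $\Xi$ be the compact group of unitary characters of the divisor group of $C$ which are trivial on $\infty$ and on the divisors pulled back from $\bp^1$. For admissible $\cF_1,\dots,\cF_k$ and an effective divisor $\kl$, put
$$
Z(u;\kl)=\int_\Xi\xi(\kl)\prod_{j=1}^kL(u_j,\cF_j,\xi)\,d\xi .
$$
This is an explicit Euler product, meromorphic for $|u_j|\le q^{1/8}$. For $I\subset\{1,\dots,k\}$, let $u^I$ be obtained from $u$ by inverting the $u_j$ with $j\in I$. Our first result confirms the prediction.

\begin{main}\label{moments}
Let $\cF_1,\dots,\cF_k$ be admissible sheaves of total rank $\rho$, any two of which are equal or geometrically non-isomorphic. There are $\kappa>0$ and $q_0$, depending only on $\rho$, such that for $q\ge q_0$
$$
\Big\langle\chi(\kl)\prod_{j=1}^kL(u_j,\cF_j,\chi)\Big\rangle=\sum_{I\subset\{1,\dots,k\}}\Big(\prod_{j\in I}w_ju_j^{M_j}\Big)Z(u^I;\kl)+O(q^{-\kappa g}),
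$$
uniformly in $D$, in $\kl$ of degree at most $\kappa g$, and in $2/3\le|u_j|\le3/2$. The poles on the right cancel.
\end{main}

The second question is how often $\chi$ is minimal. One expects this to be the generic behaviour \cite{bt}. Over $\mathbf Q$, the method of \cite{mv} produces a small power of $|D|$ such characters, and Burungale and Tian \cite{bt} show over CM fields that their number tends to infinity. We obtain a positive proportion, for any number of $L$-functions at once.

\begin{main}\label{positive}
Let $\cF_1,\dots,\cF_m$ be admissible and pairwise geometrically non-isomorphic. There are $c>0$ and $q_0$, depending only on the total rank, such that for $q\ge q_0$ and every $D$ of sufficiently large degree, at least $c\,|J(\fq)|$ characters are minimal for all the $\cF_j$.
\end{main}

Using Galois conjugation, in the spirit of Rohrlich \cite{roh}, we can come close to density one.

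\begin{main}\label{hecke}
There are absolute constants $B$ and $q_0$ with the following property. Let $q\ge q_0$, and let $f$ be a cuspidal newform on $\mathrm{PGL}_2$ over $\fq(t)$ of squarefree conductor, whose Hecke eigenvalues generate an extension of degree $n$ of $\mathbf Q^{\rm ab}$. Then the proportion of characters which are not minimal for $f$ is at most $B/n+o(1)$ as $g\to\infty$.
\end{main}

The moment in theorem \ref{moments} is the trace of Frobenius on a stalk of a perverse sheaf $K$ on $J$. A Howe dual Lie algebra acts on $K$. We show that only the representations of nearly extremal highest weight occur in the top degrees of the stalk (theorem \ref{defect}). The idea that a vanishing theorem of this shape yields the recipe, after multiplication by a Weyl denominator, is due to Sawin \cite{sawin}, who stated it as a hypothesis for another family. For quadratic Dirichlet characters, all the moments were obtained for large $q$ in \cite{bdpw,mpprw}, through uniform homological stability for braid groups.

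We prove the vanishing by microlocal analysis. For an earlier use of vanishing cycles in estimating such sums, see \cite{sawin2}. The stalk is the cohomology of a complex on the space of $1$-forms on $C$. Outside a subset of large codimension, this complex is a product of local factors at the zeros of the form. A simple zero contributes the Pl\"ucker coordinates of a Grassmannian, and a double zero contributes quadrics which cut out the Grassmannian. The remaining zeros occur in large enough codimension to be estimated crudely.

The bound $q_0$ grows with $\rho$, so no single $q$ is shown to work for all the moments. The density one statement for a single elliptic curve remains open.

\subsection*{Notations and conventions}

\paragraph{(1)} We fix $\ql\cong\mathbf C$. Cohomology is taken over $\overline{\mathbf F}_q$ and functors on sheaves are derived. We use freely the theory of weights and of perverse sheaves \cite{weil2,bbdg}.

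\paragraph{(2)} For a sheaf $\cE$ on a curve $X$, we denote by $\cE^{(d)}$ its symmetric power on $X^{(d)}$.

\paragraph{(3)} The letters $B,c$ used as constants denote positive numbers depending only on $\rho$, which may change from line to line. Constants implied by $O$ and $\ll$ may depend on $q$ and the $\cF_j$, but never on $D$ or $\kl$.

\paragraph{(4)} A complex $\cM$ on a smooth variety of dimension $n$ is called \emph{normalized perverse} if $\cM[n]$ is perverse. In that case
\begin{equation}\label{codim}
H^j_c(Y,\cM)=0\quad\text{for }j>2n-e,\text{ if $Y$ is locally closed of codimension }e.
\end{equation}

\section{Perverse sheaves attached to the class group twists}

\subsection{The exterior algebra on the Jacobian}

Fix $\cF_1,\dots,\cF_k$ as in theorem \ref{moments}. Write $i\sim j$ if $\cF_i=\cF_j$, let $k_j$ be the size of the class of $j$, and let $r_j$ be the rank of $\cF_j$. Put $\cE=\bigoplus\cF_j$. We use the same letters for the pull-backs to $C$.

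As $\bp^1$ is simply connected, the geometric monodromy group $H$ of $\cE$ is generated by unipotent subgroups. It is therefore connected and semisimple. So $\cF_j$ remains an irreducible middle extension on $C$, and $\cF_j\otimes\chi$ has cohomology only in degree one, of dimension $M_j=2r_j(g-1)+O(1)$. The hyperelliptic involution exchanges $\chi$ and $\chi^{-1}$, so duality gives (\ref{fe}). By the product formula \cite{laumon}, twisting by $\chi$ multiplies the sign by the value of $\chi$ on $r_j$ times a canonical divisor plus the conductor. This value is $1$ by our assumption on $D$.

Let $a:C^{(d)}\to J$ send $E$ to $E-d\infty$, and put
$$
K=\bigoplus_{d\ge0}a_*\cE^{(d)}[d](d/2)=\bigoplus_{\mathbf n\in\mathbf N^k}K_{\mathbf n},
$$
where $n_j$ is the degree in $\cF_j$. For $z=-a(\kl)$, orthogonality and the trace formula give
\begin{equation}\label{trace}
\Big\langle\chi(\kl)\prod_jL(u_j,\cF_j,\chi)\Big\rangle=\sum_{\mathbf n}(-u)^{\mathbf n}\tr(\Fr\mid K_{\mathbf n,z}).
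\end{equation}

\begin{lem}\label{pure}
$K$ is perverse and pure of weight $0$, and $K_{\mathbf n}=0$ unless $n_j\le M_j$ for all $j$.
\end{lem}

\begin{proof}
Purity follows from the properness of $a$. For any character $\chi$ of any $J(\mathbf F_{q^m})$, the cohomology of $K_{\mathbf n}\otimes\chi$ is $\bigotimes_j\Lambda^{n_j}H^1(C,\cF_j\otimes\chi)$, placed in degree $0$. Let $P$ be the $i$-th perverse cohomology sheaf of $K_{\mathbf n}$. By the decomposition and relative hard Lefschetz theorems, $H^*(J,P\otimes\chi)$ is concentrated in degree $-i$ and also in degree $i$. Hence it vanishes if $i\ne0$, or if some $n_j>M_j$. In these cases all the trace functions of $P$ vanish, and $P=0$ by \cite[1.1.2]{laumon}.
\end{proof}

\subsection{The Howe dual action and the defect}

Convolution makes $D^b_c(J)$ a rigid symmetric monoidal category, in which the dual is the Verdier dual pulled back by $-1$ \cite{weissauer}. We have $K=\Lambda^\bullet(\bigoplus V_j)$, where $V_j=a_*\cF_j[1](1/2)$ is self-dual of dimension $M_j$. Its self-duality is symmetric, as one sees on $H^1(C,\cF_j)$.

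Let $V$ be a symmetrically self-dual object of dimension $M$. Then $\mathfrak{so}_{2k}$ acts on $\Lambda^\bullet(V^{\oplus k})$: the subalgebra $\mathfrak{gl}_k$ acts naturally with a shift by $-M/2$, and the remaining root vectors act by multiplication and contraction with the form. Indeed, the commutation relations are identities in the Brauer category, polynomial in $M$, which hold for all orthogonal groups \cite{howe}. Therefore
$$
\kg=\prod_{\text{classes of }j}\mathfrak{so}_{2k_j}
$$
acts on $K$, and the action commutes with Frobenius.

A \emph{module of level} $\mathbf m=(m_j)$ is a finite-dimensional $\mathbf N^k$-graded $\kg$-module in which the part of degree $\mathbf n$ has weight $\mathbf n-\mathbf m/2$. Thus $H^{-i}(K_z)$ has level $\mathbf M=(M_j)$. Up to a monomial, the Weyl denominator of $\kg$ is
$$
\delta(u)=\prod_{i<j,\ i\sim j}(u_j-u_i)(1-u_iu_j).
$$
For any finite-dimensional graded space $Q$, with Hilbert polynomial $\mathrm{ch}\,Q=\sum\dim Q_{\mathbf n}u^{\mathbf n}$, define the \emph{defect}
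$$
\df_{\mathbf m}(Q)=\max\big\{\min(n_j,\ m_j+2k_j-2-n_j)\ :\ u^{\mathbf n}\text{ occurs in }\delta\cdot\mathrm{ch}\,Q,\ 1\le j\le k\big\}.
$$
It has two properties. The first follows from Weyl's character formula and the second from the definition.

\begin{itemize}
\item[(D1)] The defect of a module of level $\mathbf m$ is the maximum of the defects of its irreducible constituents. The irreducible $\mathfrak{so}_{2k}$-module of level $m$ and highest weight $\lambda$ has defect $m/2-|\lambda_k|+k-1$. For a product of Lie algebras one takes the maximum over the factors.
\item[(D2)] If the degrees of $Q'$ and the vector $\mathbf m'-\mathbf m$ lie in $[0,b]^k$, then $\df_{\mathbf m'}(Q\otimes Q')\le\df_{\mathbf m}(Q)+b$.
\end{itemize}

The following is our main geometric result. It is proved in \S\ref{micro}, for every odd $q$.

\begin{thm}\label{defect}
For $z=-a(\kl)$ and all $i\ge0$, we have
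$$\df_{\mathbf M}H^{-i}(K_z)\le B(i+\deg\kl)+O(1).$$
\end{thm}

\subsection{A bound for the Betti numbers}

For $1\le i\le\rho$, let $S_i=\{x\in C:\dim\cE_x<i\}$, and let $\cL_i$ be the extension by zero of the constant sheaf on $C-S_i$. By unipotence, $\cE$ is a successive extension of the $\cL_i$ on each strict henselization of $C$. Taking symmetric powers, we get:

\begin{lem}\label{local}
On each strict henselization of $C^{(d)}$, the sheaf $\cE^{(d)}$ is a successive extension of the direct images of $\boxtimes_i\cL_i^{(d_i)}$ under the addition maps $\prod_{i=1}^\rho C^{(d_i)}\to C^{(d)}$.
\end{lem}

\begin{prop}\label{betti}
If $\deg\kl\le g$, then $\sum_i\dim H^i(K_z)\ll B^g$.
\end{prop}

\begin{proof}
We bound the cohomology of $\cE^{(d)}$ on the projective space $\bp^n=a^{-1}(z)$, for $d\le\sum M_j$. The addition maps are finite and flat between smooth varieties, so the inverse images of $\bp^n$ are local complete intersections. The sheaves of lemma \ref{local} are extensions by zero along affine open immersions. Hence $\cE^{(d)}|_{\bp^n}$ is normalized perverse. For a general flag, its compactly supported cohomology on $\bp^j-\bp^{j-1}$ lies in a single degree \cite[Lemma 3.3]{beil}. So it suffices to bound its Euler characteristic on each $\bp^j$.

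By a theorem of Deligne, sheaves on a proper variety whose reductions modulo $\ell$ have \'etale locally the same class in the Grothendieck group have the same Euler characteristic \cite[2.12]{ill1}. We may thus replace $\cE$ by $\bigoplus\cL_i$. By inclusion and exclusion, at the cost of adding $O(1)$ points to $\kl$, we may also take the $S_i$ empty. We are left with the Euler characteristic of the variety of tuples $(E_1,\dots,E_\rho)$ with $\sum E_i\in\bp^j$.

The affine part of $E_i$ is an ideal $c_i\cdot(a_i,\,b_i+\sqrt D)$, for unique polynomials with $a_i,c_i$ monic, $\deg b_i<\deg a_i$ and $a_i\mid b_i^2-D$. Fixing the degrees of $E_i,a_i,c_i$ gives $O(g^B)$ strata. The function which defines $\sum E_i+\kl$, normalized at infinity, is characterized by its pole order and by the fact that it divides the $2^{\rho+1}$ products of generators of these ideals and of $\kl$. Membership in $\bp^j$ is a linear condition on it. Take all the quotients as further unknowns. Each stratum is then the bijective image of a variety defined by $R$ equations of degree at most $e=2\rho$ in $N$ variables, where $N+R\le Bg+O(1)$. The sum of the compactly supported Betti numbers of such a variety is at most $3(e+2)^{N+R}$ by \cite[Theorem 12]{katz}.
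\end{proof}

\section{Consequences for the $L$-functions}

In this section we assume theorem \ref{defect}, and we take $q$ large in terms of $\rho$.

\subsection{The Euler products}

For $u,v\in\mathbf C^k$ put
$$
Z(u,v)=\int_\Xi\prod_j\frac{L(u_j,\cF_j,\xi)}{L(v_j,\cF_j,\xi)}\,d\xi,\qquad
Y(u,v)=\frac{\prod_{i,j}(1-u_iv_j)}{\prod_{i<j}(1-u_iu_j)\prod_{i\le j}(1-v_iv_j)},
$$
where the products in $Y$ are restricted to $i\sim j$.

\begin{lem}\label{euler}
The functions $Z(u,v)/Y(u,v)$ and, for $\deg\kl\le g$, $\delta(u)Z(u;\kl)$ are holomorphic and $\ll B^g$ on the polydisc of radius $q^{1/8}$. On a polydisc of radius $1+O(1/g)$,
$$
Z(u,v)/Y(u,v)=1+O\Big((\log g)^B\max_j\big(|u_j-1|+|v_j-1|\big)\Big).
$$
\end{lem}

\begin{proof}
The integral is a product of factors $Z_P$ over the places $P$ of $\fq(t)$, and $|Z_P-1|\le1/2$ on the polydisc of radius $q^{1/8}$. Let $P$ be a finite non-singular place of degree $n$. Put $\eta=1,-1,0$ according as $P$ is split, inert or ramified, and let $t_j,t_j'$ be the traces of $\Fr_P,\Fr_P^2$ on $\cF_j$. The terms of odd degree average to zero, and $Z_P=1+b_Pq^{-n}+O(q^{-3n/2})$ with
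$$
b_P=\frac{1+\eta}2\Big(\sum_jt_j(u_j^n-v_j^n)\Big)^2+\frac{1-\eta}2\sum_jt_j'(u_j^{2n}-v_j^{2n}).
$$
Apply $nq^{-n}\sum_{\deg P=n}$. By the Riemann hypothesis, $t_it_j$ gives $1$ if $i\sim j$ and $0$ otherwise, $t_j'$ gives $-1$, and the terms containing $\eta$ give $0$. The errors are at most $\varepsilon_n=B\min(1,(g+O(1))q^{-n/2})$. The main terms add up to $\log Y$.

Thus $\log(Z/Y)$ is a bounded holomorphic function plus a series whose $n$-th term consists of at most $B$ monomials of degree $2n$, with coefficients at most $\varepsilon_n/n$. This gives the first bound. For $Z(u;\kl)$, take $v=0$ and modify at most $\deg\kl$ local factors. On the smaller polydisc, $|\log(Z/Y)|\le B\log\log g+O(1)$, and the first derivatives of $\log(Z/Y)$ are $O(\log g)$. Since $Z=Y=1$ when $u=v$, the last assertion follows.
\end{proof}

\subsection{The moments}

\begin{proof}[Proof of theorem \ref{moments}]
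Let $P(u)$ be the product of $\delta(u)$ with (\ref{trace}), and put $\theta=1/(2k)$. By theorem \ref{defect} there is $c\le1$ such that $H^{-i}(K_z)$ has defect at most $\theta g$ when $i$ and $\deg\kl$ are at most $cg$ and $g$ is large. As Frobenius commutes with $\kg$, the contribution of such a group to (\ref{trace}) is a linear combination of the characters of its constituents. It therefore contributes to $P$ only monomials in which each $n_j$ is within $\theta g$ of $0$ or of $M_j+2k_j-2$. The groups with $i>cg$ have weights at most $-i$. By proposition \ref{betti}, they contribute $O(B^gq^{-cg/2})$ to each coefficient.

Let $P_0$ be the part of $P$ in which all $n_j\le\theta g$. By (\ref{fe}), we have $P(u)=w_ju_j^{M_j+2k_j-2}P(u^{\{j\}})$. Hence, for $1/2\le|u_j|\le2$,
\begin{equation}\label{corners}
P(u)=\sum_I\Big(\prod_{j\in I}w_ju_j^{M_j+2k_j-2}\Big)P_0(u^I)+O(B^gq^{-cg/2}).
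\end{equation}

A function on $C$ whose only pole is at $\infty$, of order at most $2g$, is a polynomial in $t$. So $\langle\chi(E)\rangle=\int_\Xi\xi(E)\,d\xi$ for every effective $E$ of degree at most $2g$, and $P_0$ is a truncation of $\delta(u)Z(u;\kl)$. By lemma \ref{euler} and Cauchy's inequality, the two differ by $O(B^gq^{-\theta g/8})$ for $|u_j|\le2$.

After this substitution, the sum in (\ref{corners}) is $\delta$ times the main term of the theorem. It is antisymmetric in $u_i,u_j$ for $i\sim j$ and satisfies the functional equations of $P$, so it is divisible by $\delta$. Finally, apply Cauchy's formula on the annuli $R_j^{-1}\le|u_j|\le R_j$, with $3/2<R_1<\dots<R_k<2$. On the products of their boundary circles $|\delta|$ is bounded below. We obtain the theorem with an error $O(B^gq^{-cg})$, which suffices for large $q$.
\end{proof}

\subsection{The non-vanishing}

We compute mollified moments from ratios, following Conrey and Snaith \cite{cs}. Put $N=\lfloor cg\rfloor$ with $c$ small. Let $L^*(\cF,\chi)$ be $L(1,\cF,\chi)$ if $w=1$, and $-L'(1,\cF,\chi)/M$ if $w=-1$. Define the real number
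$$
X_\cF(\chi)=L^*(\cF,\chi)\cdot\frac{24}{N^4}\,[v^N]\,\frac1{(1-v)^5L(v,\cF,\chi)},
$$
where $[v^N]$ extracts a coefficient. It vanishes unless $\chi$ is minimal for $\cF$.

\begin{prop}\label{mollified}
Suppose that each sheaf $\cF$ in the list $\cF_1,\dots,\cF_k$ occurs $k(\cF)\le2$ times. Then
$$
\Big\langle\prod_jX_{\cF_j}\Big\rangle=\prod_\cF m_{k(\cF)}(\cF)+o(1),
$$
where $m_1(\cF),m_2(\cF)$ depend only on $M,w,N,g$. For large $g$, we have $1/3\le m_1\le B$ and $|m_2|\le B$.
\end{prop}

\begin{proof}
The product of the mollifiers is a linear combination of the $\chi(\kl)$ with $\deg\kl\le kN$, and the sum of the absolute values of its coefficients is $O(q^{kN})$. Take $kc\le\kappa/2$ and apply theorem \ref{moments}. Up to $o(1)$, the mean value is obtained from
$$
\sum_I\Big(\prod_{j\in I}w_ju_j^{M_j}\Big)Z(u^I,v),\qquad u_j=e^{\alpha_j/g},
$$
by integrating over $|\alpha_j|=j$ and $|v_j|=1-1/g$ against
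$$
\prod_j\frac{24}{N^4}\,\frac{e_j\,d\alpha_j\,dv_j}{(2\pi i)^2\,\alpha_j(1-v_j)^5v_j^{N+1}}.
$$
Here $e_j=1$ if $w_j=1$, and $e_j=-g/(M_j\alpha_j)$ otherwise.

The function $Y$ has as many factors in its numerator as in its denominator. So $|Y(u^I,v)|\le B\prod_j(g|1-v_j|)^2$ on the contour. Moreover $\int g^{-1}|1-v|^{-2}|dv|\le B$. By lemma \ref{euler}, replacing $Z$ by $Y$ changes the integral by $O((\log g)^B/g)$. The integral with $Y$ is a product over the classes. Its factors are the $m_{k(\cF)}(\cF)$, and they are bounded by $B$.

For a single sheaf the integrand is $\big(1-uv+wu^M(1-v/u)\big)/(1-v^2)$. Hence $m_1$ is $24N^{-4}$ times the coefficient of $v^N$ in
$$
\frac2{(1+v)(1-v)^5}\quad(w=1),\qquad\frac1{(1+v)(1-v)^5}\Big(1+\frac{2v}{M(1-v)}\Big)\quad(w=-1).
$$
In both cases $m_1\ge1/2+o(1)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{positive}]
Put $X=\prod_{j=1}^mX_{\cF_j}$. By Cauchy--Schwarz and proposition \ref{mollified}, the proportion of $\chi$ with $X(\chi)\ne0$ is at least $\langle X\rangle^2/\langle X^2\rangle\ge c$.
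\end{proof}

\begin{proof}[Proof of theorem \ref{hecke}]
An element $\sigma$ of $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q^{\rm ab})$ fixes $\chi$ and $\sqrt q$. So it takes the polynomial $L(u,f,\chi)$ to $L(u,f^\sigma,\chi)$, and the $n$ conjugates of $f$ have the same minimal characters. Two geometrically isomorphic admissible sheaves differ at most by the twist $(-1)^{\deg}$. We can therefore choose $R\ge n/2$ conjugates with pairwise geometrically non-isomorphic sheaves $\cF_j$.

Put $X=R^{-1}\sum_jX_{\cF_j}/m_1(\cF_j)$. Proposition \ref{mollified}, used only in total rank at most $4$, gives $\langle(X-1)^2\rangle\le B/R+o(1)$. Since $X(\chi)=0$ when $\chi$ is not minimal, the theorem follows.
\end{proof}

\section{Microlocal analysis of the stalks}\label{micro}

We now prove theorem \ref{defect}. We work over $\overline{\mathbf F}_q$ and omit Tate twists.

\subsection{Preliminaries on microlocalization}

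We need a version of Sato's microlocalization \cite{ks} which is valid in characteristic $p$. For a function $W$ and a complex $\cS$ on a variety, let $\Phi_W(\cS)$ be the complex of nearby cycles at $\epsilon=0$ of $\cS\otimes\cL_\psi(W/\epsilon)$, where $\cL_\psi$ is an Artin--Schreier sheaf. Pull-backs along projections are omitted from the notation. By \cite[\S4]{ill2} and \cite[1.3.1.2]{laumon}, we have:

\begin{itemize}
\item[(V1)] $\Phi_W$ is perverse exact. It commutes with smooth pull-back, with proper direct image, and with duality up to the sign of $W$.
\item[(V2)] $\Phi_{W_1+W_2}(\cS_1\boxtimes\cS_2)=\Phi_{W_1}(\cS_1)\boxtimes\Phi_{W_2}(\cS_2)$.
\item[(V3)] $\Phi_W(\cS)=0$ on $Y\times\ba^1$, if $\cS$ comes from $Y$ and $W$ is the coordinate of $\ba^1$.
\end{itemize}

The next lemma is an analogue of dimensional reduction \cite[Appendix]{davison}.

\begin{lem}\label{inversion}
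Let $z_1,\dots,z_n$ be functions on $Y$ with zero locus $i:Y_0\to Y$, let $p:Y\times\ba^n\to Y$ be the projection, and let $W=\sum\zeta_jz_j$, where the $\zeta_j$ are the coordinates of $\ba^n$. For $\cS$ on $Y$, the complex $\Phi_W(\cS)$ is supported on $Y_0\times\ba^n$, and restriction to $Y_0$ gives $p_!\Phi_W(\cS)\cong i_*i^*\cS[-2n]$.
\end{lem}

\begin{proof}
The first assertion follows from (V3). The second is clear if $\cS$ is supported on $Y_0$, so assume $i^*\cS=0$. Extend $\cS\otimes\cL_\psi(W/\epsilon)$ by zero to $Y\times\bp^n$. Its direct image on $Y$ is zero. It is thus enough to show that its nearby cycles vanish along the hyperplane at infinity.

In a standard chart $X\times\ba^1$, with this hyperplane given by $s=0$, the complex is the pull-back under $(x,s,\epsilon)\mapsto(x,s\epsilon)$ of a complex $\mathcal N$ on $X\times\ba^1$ which vanishes on $X\times0$. Its nearby cycles are therefore the Verdier specialization of $\mathcal N$ along $X\times0$. The restriction of the specialization to the zero section is $\mathcal N|_{X\times0}=0$, by \cite[(SP5)]{verdier}.
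\end{proof}

The case $Y=\ba^1$, together with duality and (V2), gives:

\begin{itemize}
\item[(V4)] Let $W=\sum_{b=1}^ns_bt_b$, where $(s,t)$ is part of an \'etale coordinate system, and let $i$ be the inclusion of $\{s=t=0\}$ in $\{s=0\}$. Restriction to $\{s=0\}$ identifies $\Phi_W(\ql)$ with $i_*i^!\ql=i_*\ql[-2n]$. For $n=1$, the Gysin map $\ql|_{s=0}[-2]\to\Phi_W(\ql)$ is an isomorphism on the stalks along $s=t=0$.
\end{itemize}

Now let $\Delta\subset Y$ be smooth varieties, $N^*$ the conormal bundle, and $\cS$ a perverse sheaf on $Y$. A \emph{phase} is a linear map from a finite-dimensional space $V$ to local sections of the ideal of $\Delta$. It defines a function $W$ on $Y\times V$ and a map $\gamma:\Delta\times V\to N^*$.

Suppose that $\gamma$ is surjective. Write $W=\sum\zeta_j(y,v)z_j$ in local equations $z_j$ of $\Delta$. The map $(y,v)\mapsto(y,\zeta)$ is smooth near $\Delta\times V$. So $\Phi_W(\cS)$ is supported there on $\Delta\times V$, and is locally a pull-back by $\gamma$. Pull-back along a vector bundle is fully faithful, hence $\Phi_W(\cS)=\gamma^*\cG$ for a unique $\cG$. Any two such phases lie in their direct sum, and the base change maps are isomorphisms. Thus $\cG$ is canonically defined on $N^*$, $\cG[\operatorname{codim}\Delta]$ is perverse, and $\cG$ is compatible with external products. An arbitrary phase can be enlarged to a surjective one, which gives a canonical map
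\begin{equation}\label{bc}
\gamma^*\cG\longrightarrow\Phi_W(\cS)|_{\Delta\times V}.
\end{equation}

\subsection{Reduction to the diagonal}

Let $\Omega=H^0(C,\Omega^1_C)$. We identify $\omega=\phi\,dt/\sqrt D$ with $\phi\in H^0(\bp^1,\mathcal O(g-1))$, so that $\dv\omega=\pi^*\dv\phi$. Put $l=\deg\kl$. Let $\cS_d$ be the direct image of $\cE^{(d)}[d]$ under the map $E\mapsto E+\kl$ to $C^{(d+l)}$. Then $\bigoplus a_*\cS_d$ is the translate of $K$ which has $K_z$ as its stalk at $0$.

Choose a linear lift of $\Omega=T_0^*J$ to functions near $0$. This is a phase for $\{0\}\subset J$, with function $W$. Put
$$
\mu=\bigoplus_d\Phi_W(a_*\cS_d)|_{0\times\Omega}=\bigoplus_d\big(a_*\Phi_{W\circ a}(\cS_d)\big)|_{0\times\Omega}.
$$
It is normalized perverse on $\Omega$, and $\kg$ acts on it. By lemma \ref{inversion},
\begin{equation}\label{stalk}
H^{-i}(K_z)=H_c^{2g-i}(\Omega,\mu).
\end{equation}

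Let $\Sigma$ be the divisor on $\bp^1$ which is the sum of $\pi_*\kl$, the singular points of $\cE$, and $\infty$. Let $U$ be the complement of $\Sigma$ and of the branch points. Recall that the cotangent space of a symmetric power of $C$ at $E$ is $H^0(\Omega^1_C|_E)$.

\begin{lem}\label{support}
Let $W'$ be a function defined near a point $(E,v)$ of $C^{(d+l)}\times V$. Suppose that its differential along the first factor is $\omega|_E$, for a form $\omega$ defined near $E$. If $\Phi_{W'}(\cS_d)$ is non-zero at $(E,v)$, then $E\le\rho(\dv\omega+\pi^*\Sigma)$.
\end{lem}

\begin{proof}
By lemma \ref{local} and excision, we may replace $\cS_d$ by the constant sheaf on a product $\prod_{i=1}^\rho C^{(d_i)}$, mapped by $(E_i)\mapsto\kl+\sum(E_i+S_i')$ with $S_i'\subset S_i$. On this product $W'$ is smooth unless $E_i\le\dv\omega$ for all $i$. Now apply (V3).
\end{proof}

The \emph{diagonal} $\Delta\subset C^{(d+l)}$ consists of the divisors $\pi^*F$ or $\pi^*F+\infty$, according to parity. It lies in $a^{-1}(0)$. It is a component of the fixed locus of the hyperelliptic involution, so its conormal space at $E$ consists of the anti-invariant forms on $E$. Let $\cG_d$ be the complex on the conormal bundle attached to $\cS_d$, and let $\gamma(E,\omega)=\omega|_E$. We define $\mu^\Delta$ on $\Omega-\{0\}$ as the direct image of $\bigoplus_d\gamma^*\cG_d$. By lemma \ref{support}, this is a direct image under a finite map.

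Near a divisor of $\Delta$, the triple $(C^{(d+l)},\Delta,\cS_d)$ is \'etale locally the product of the analogous triples for the parts lying over the different points of $\bp^1$. Hence, \'etale locally near $\phi$, we have a canonical factorization
\begin{equation}\label{factor}
\mu^\Delta=\bigotimes_{x\in\dv\phi+\Sigma}\mu_x .
\end{equation}
Let $m_x$ be the order of $\phi$ at $x$, and let $\Sigma_x$ be the part of $\Sigma$ at $x$. The factor $\mu_x$ is defined on the smooth space $T_x$ of pairs consisting of a divisor $F$ of degree $m_x$ near $x$ and a trivialization of $\mathcal O(g-1)(-F)$ on the subscheme $\rho(F+\Sigma_x)$. It is normalized perverse on $T_x$. To see this, pull it back to a space of polynomials of very large degree, on which both $\gamma$ and the map to $T_x$ are smooth. In particular $\dim T_x$, the cohomological degrees of $\mu_x$, and its degrees in $\mathbf N^k$ are all between $0$ and $2\rho(m_x+\deg\Sigma_x)$.

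Call a zero of $\phi$ \emph{simple} or \emph{double} only if it lies in $U$. Let $\nu(\phi)$ be the degree of $\dv\phi+\Sigma$ minus the number of simple zeros, and let
$$
\Omega^\circ=\{\phi\ne0:\ \nu(\phi)\le g/(4\rho^3)\}.
$$
This is an open set, whose complement has codimension at least $\frac12(g/(4\rho^3)-\deg\Sigma)$. By polynomial interpolation, the local map from $\Omega^\circ$ to the product of the $T_x$ over the non-simple $x$ is smooth.

\begin{prop}\label{diagonal}
\begin{enumerate}
\item[(1)] At a simple zero $x$, with $\pi^{-1}(x)=\{x',x''\}$, the factor $\mu_x$ is the pull-back of the local system $\cA$ on $U$ with fibres
$$\cA_x=\bigoplus_n\Lambda^n\cE_{x'}\otimes\Lambda^n\cE_{x''}.$$
\item[(2)] On $\Omega^\circ$ we have $\mu=\mu^\Delta\oplus\mu'$, where $\mu'$ is supported in codimension at least $g/\rho^2$.
\item[(3)] The subobject $\mu'$ is $\kg$-stable, so $\kg$ acts on $\mu^\Delta|_{\Omega^\circ}$.
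\end{enumerate}
\end{prop}

\begin{proof}
We first show that (\ref{bc}) is an isomorphism on $\Delta\times\Omega^\circ$, and that $\Phi_{W\circ a}(\cS_d)$ is supported on $\Delta\times\Omega^\circ$ in a neighbourhood of it. Consider a point $(E,\omega)$ which satisfies the inequality of lemma \ref{support}. Write $E=E'+\pi^*F$, where $F$ is supported at the simple zeros and $E'$ away from them. Then $\deg E'\le g$.

Near $\pi^*F$, pass to the finite cover on which the points are ordered. Let $x_b',x_b''$, $1\le b\le\deg F$, be their coordinates on the two sheets, and put $s_b=x_b'-x_b''$. The coefficients are locally constant in these variables. Let $y$ denote the coordinates near $E'$, and let $z_j(y)$ be equations of the diagonal there. For the given phase, or any enlargement of it, we can write
$$
W=\sum_bs_bt_b+\sum_j\zeta_jz_j .
$$
On $\{s=z=0\}\times\Omega$, the function $t_b$ is the value of $\omega/dt$ at $x_b'$, and $\zeta$ is the conormal vector defined by $\omega$. The zeros under $F$ are simple, and $\Omega$ surjects onto the conormal space at $E'$. Therefore the map $(s,t,y,\zeta)$ is smooth, for the given phase as well as for its enlargement. Both claims now follow from (V1), (V2), (V4) and lemma \ref{inversion}.

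(1) Apply this computation to $F=nx$. By (V4) we obtain $\cE_{x'}^{\otimes n}\otimes\cE_{x''}^{\otimes n}$ in degree $0$, tensored with a line which is canonically trivialized by restriction to $\{s=0\}$. The exchange of the two sheets preserves this trivialization. For $n\ge2$, each factor of $\mathfrak S_n\times\mathfrak S_n$ acts non-trivially on the line, because $W$ is smooth on the quotient by that factor. So it acts by the sign. Taking invariants gives (1).

(2) We have shown that $\mu=\mu^\Delta\oplus\mu'$, where $\mu'$ comes from the divisors $E\in a^{-1}(0)-\Delta$ which satisfy lemma \ref{support}. Remove all the fibres of $\pi$ from such an $E$. The remainder $E_0$ is equivalent to a multiple of $\infty$ and is not diagonal, so $\deg E_0\ge2g+1$. At most $g$ of this degree lies over the non-simple points, and over the simple zeros the multiplicities are at most $\rho$. Hence there are $m\ge g/\rho^2$ points $p_1,\dots,p_m$, lying over distinct simple zeros, which have the same positive multiplicity in $E_0$.

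Fix the other zeros of $\phi$. There are then finitely many possibilities for the rest of $E_0$, hence for the class of $\sum p_i$. This divisor has degree at most $g$ and contains no fibre of $\pi$, so it is determined by its class. The locus of such $\phi$ therefore has codimension at least $m$.

(3) Locally, $\mu^\Delta$ is the tensor product of a local system with a smooth pull-back from a space of dimension at most $2\rho\nu<g/\rho^2$. So none of its simple constituents is supported in codimension $\ge g/\rho^2$, and $\operatorname{Hom}(\mu',\mu^\Delta)=0$.
\end{proof}

\subsection{The double zeros and the Pl\"ucker quadrics}

Let $\mathrm{Gr}$ be the Grassmannian of $\rho$-planes in $\cE_x\oplus\cE_x^*$. We regard the elements of $\cA_x$ as minors of a matrix $\cE_x\to\cE_x^*$, that is, as Pl\"ucker coordinates of its graph. Then $\cA_x=H^0(\mathrm{Gr},\mathcal O(1))$ is an irreducible representation of $\mathrm{SL}_{2\rho}$.

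Let $T\to U^{(2)}$ be the space which carries the factor $\mu_x$ of a double zero, and let $j$ be the inclusion of the complement of the discriminant. By (\ref{factor}), $j^*\mu_x=j^*\cA^{(2)}$. The image of $\mu_x$ in $j_*j^*\mu_x$ is a perverse subobject of a pull-back from $U^{(2)}$. As $T\to U^{(2)}$ is smooth with connected fibres, this image is itself the pull-back of a subobject $\cZ_2$ \cite[4.2.6]{bbdg}. It contains the intermediate extension $\cA^{(2)}$, and the quotient of $j_*j^*\cA^{(2)}$ by the latter is $(\Sym^2\cA)[-1]$ on the discriminant. So there is a local system $\cR\subset\Sym^2\cA$ on $U$, and an exact sequence of normalized perverse sheaves
\begin{equation}\label{z2}
0\to\cA^{(2)}\to\cZ_2\to\cR[-1]\to0,
\end{equation}
whose extension class is the Gysin map of the discriminant.

\begin{prop}\label{plucker}
The space of quadrics $\cR_x$ is stable under $\mathrm{SL}_{2\rho}$, and its zero set is $\mathrm{Gr}$.
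\end{prop}

\begin{proof}
The question is \'etale local. We may replace $C\to\bp^1$ by two copies of $\ba^1$, carrying constant sheaves $E_+$ and $E_-$ of rank $\rho$. Write $A$ and $R$ for $\cA_x$ and $\cR_x$. Let $Y_n$ be the space of pairs $(f_+,f_-)$ of monic polynomials of degree $n$, with diagonal $f_+=f_-$. We use the phase
$$
W_n=\text{sum of the finite residues of }\ \phi\,(f_+/f_-)\,dt .
$$
Let $\phi$ range over the space $\ba^N$ of monic polynomials of a large degree $N$. For $n\le N$, the map $\gamma$ is an affine bundle of rank $N-n$. So the part $\mu_n$ of $\mu^\Delta$ which comes from $Y_n$ is normalized perverse on $\ba^N$, and is computed by $\Phi_{W_n}$.

\emph{Stability.} Order the roots $x_b',x_b''$ of $f_+,f_-$. On the divisor $x_{n+1}'=x_{n+1}''$, which is $\ba^{2n}\times\ba^1$, we have $W_{n+1}=W_n$. Apply $\Phi$ to the restriction map and to the Gysin map of this divisor, and take direct images to $\ba^N$. We use compact supports for the first map and ordinary direct images for the second. The two agree on $\Phi_{W_n}$, whose support is finite over $\ba^N$. Now contract with a vector of $E_+^*\otimes E_-^*$, respectively multiply by a vector of $E_+\otimes E_-$, and symmetrize. We obtain morphisms $\mu_{n+1}\to\mu_n$ and $\mu_n\to\mu_{n+1}$.

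We compute them at a squarefree $\phi$. The critical points are the pairs of tuples of zeros of $\phi$ which agree up to order. Near such a point on the divisor, $W_{n+1}=W_n+st$ with $s=x_{n+1}'-x_{n+1}''$. By (V2) and (V4), the restriction map deletes the last pair of points if they are equal, and is zero otherwise. The Gysin map is a non-zero constant times the sum, over the zeros $x$, of the operation which appends $(x,x)$.

So, up to non-zero scalars depending only on $n$, our morphisms act on $A^{\otimes N}$ as the sum over the factors of the contraction, respectively the exterior multiplication, on $A=\bigoplus\Lambda^mE_+\otimes\Lambda^mE_-$. These are the off-diagonal blocks of $\mathfrak{sl}_{2\rho}$, and they generate it. Being morphisms of perverse sheaves, they preserve the image in $j_*j^*$. At a general point of the discriminant they therefore preserve $R\otimes A^{\otimes(N-2)}$ in degrees $n\le N$. Hence $R$ is stable.

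\emph{The zero set.} The dual of $H_c^{2N}(\ba^N,\mu_n)$ is $\operatorname{Hom}(\mu_n,\ql)$. A symmetric linear form on the degree $n$ part of $A^{\otimes N}$ defines a map $\mu_n\to j_*\ql$. The quotient $j_*\ql/\ql$ has no perverse subobject supported in codimension two. So the map factors through $\ql$ if and only if the form kills $R\otimes A^{\otimes(N-2)}$. Thus $H_c^{2N}(\ba^N,\mu_n)$ is the degree $n$ part of $\Sym^NA/(R\cdot\Sym^{N-2}A)$. On the other hand, lemma \ref{inversion} gives
$$
H_c^{2N}(\ba^N,\mu_n)=H_c^{2n}\big(\ba^n,E_+^{(n)}\otimes E_-^{(n)}\big)=\Sym^n(E_+\otimes E_-).
$$
Let $e_0$ span the degree $0$ part of $A$, and let $N\to\infty$. We find that the chart $e_0\ne0$ of the zero scheme of $R$ has a graded coordinate ring whose Hilbert function is that of a polynomial ring in $\rho^2$ variables. So the chart has dimension $\rho^2$. Every irreducible component of the zero set is $\mathrm{SL}_{2\rho}$-stable. As $A$ is irreducible, it meets this chart and contains the closed orbit $\mathrm{Gr}$. Since $\dim\mathrm{Gr}=\rho^2$, it equals $\mathrm{Gr}$.
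\end{proof}

The monodromy of $\cA$ is generated by $H$ and by the exchange of the sheets. The latter acts on matrices by transposition, hence on $\mathrm{Gr}$ by the orthogonal complement for the standard symplectic form of $\cE_x\oplus\cE_x^*$. The connected centralizer of $H$ in the symplectic group is $G=\prod\mathrm{SO}_{2k_j}$. It commutes with the monodromy. So $G$ acts on $\cA$, on $\cR$ and on $\cZ_2$, and $\cA_x$ is a module of level $2\mathbf r=(2r_j)$.

The fixed points of the monodromy on $\mathrm{Gr}$ are the $H$-stable Lagrangians. These are the sums, over the classes, of subspaces $\cF_{j,x}\otimes L_j$ with $L_j\subset\ql^{2k_j}$ maximal isotropic. They form finitely many closed $G$-orbits, on which $\mathcal O(1)$ has weight $(r_j,\dots,r_j,\pm r_j)$ for each factor. We shall not need to compare this action of $G$ with the action of $\kg$ on $\mu$, because the defect depends only on the grading.

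\subsection{The Koszul model}

Let $U'\subset U$ be a non-empty open set. The normalized perverse sheaves on $\coprod_sU'^{(s)}$ form a symmetric monoidal abelian category under direct image by addition, with an exact tensor product. In this category, put
$$
\cZ=\bigoplus_s\cZ_s=\Sym(\cA)\otimes_{\Sym(\cA^{(2)})}\Sym(\cZ_2).
$$
By (\ref{z2}), $\Sym(\cZ_2)$ has a filtration with graded pieces free over $\Sym(\cA^{(2)})$. So $\cZ$ is a filtered algebra with a $G$-action, and
\begin{equation}\label{gr}
\operatorname{gr}\cZ=\Sym(\cA)\otimes\Sym(\cR[-1]).
\end{equation}
It follows that $\cZ$ factorizes over disjoint divisors, and that the stalks of $\cZ_s$ lie in degrees at most $s/2$. Let $Y_s\subset U'^{(s)}$ be the open set where all the multiplicities are at most $2$. On $Y_s$, the sheaf $\cZ_s$ is the subobject of $j_*j^*\cA^{(s)}$ which is locally a product of copies of $\cA$ and $\cZ_2$.

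\begin{prop}\label{koszul}
For any local system $\cL$ of rank one on $U'$,
$$
\df_{2s\mathbf r}H_c^{2s-i}\big(Y_s,\cZ_s\otimes\cL^{(s)}\big)\le4\rho i+O(1),
$$
uniformly in $s$, $U'$ and $\cL$.
\end{prop}

\begin{proof}
We begin with $U'^{(s)}$ in place of $Y_s$. By (\ref{gr}) and the K\"unneth formula, there is a multiplicative $G$-equivariant spectral sequence starting from the free graded commutative algebra on
$$
A=H^2_c(\cA\otimes\cL),\quad Q=H^2_c(\cR\otimes\cL^2),\quad H^1_c(\cA\otimes\cL),\quad H^1_c(\cR\otimes\cL^2).
$$
These generators have $(s,i)=(1,0),(2,1),(1,1),(2,2)$ respectively. The first differential is a derivation. It vanishes on the first and third spaces, maps the fourth to the tensor product of these two, and induces the natural map $Q\to\Sym^2A$. Filter by the degree in the fourth space. We see that the abutment is a subquotient of $\mathsf K\otimes\mathsf E$, where $\mathsf K$ is the homology of the Koszul complex $\Sym A\otimes\Lambda Q$, and $\mathsf E$ is free on the last two spaces.

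The module $\mathsf K$ is finitely generated over $\Sym A$ and is killed by the image of $Q$. The space $A^*$ is an eigenspace of the monodromy in $\cA_x^*$. By proposition \ref{plucker}, $\mathsf K$ is therefore supported on the cone over the closed orbits described above. By the Borel--Weil theorem, the degree $s$ part of the coordinate ring of the cone over such an orbit is irreducible, of highest weight $s(r_j,\dots,r_j,\pm r_j)$ for each factor. Now $\mathsf K$ has a finite equivariant filtration by finitely generated modules over these rings. So the highest weights of $\mathsf K_s$ are within $O(1)$ of these weights, and $\df_{2s\mathbf r}\mathsf K_s=O(1)$ by (D1). The bound is uniform: $\dim Q$ is bounded, and there are at most three possibilities for $A$, since $H\times\{\pm1\}$ has two characters. On $\mathsf E$ we have $s=i$. So (D2) gives the bound $2\rho i+b$ on $U'^{(s)}$, with $b=O(1)$.

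We prove the bound $4\rho i+b$ on $Y_s$ by induction on $s$. By excision, it suffices to treat $H_c^{2s-i-1}$ of the complement. Stratify the complement by the degree $e\ge3$ of the part with multiplicities at least $3$. This part varies in a space of dimension at most $e/3$. The fibres are spaces $Y_{s-e}$ for smaller open sets, and on them the sheaf is $\cZ_{s-e}\otimes\cL^{(s-e)}$ tensored with a complex in degrees at most $e/2$. So the groups $H_c^{2(s-e)-i'}$ of the fibres which intervene satisfy
$$
i'\le i+1-2e+2e/3+e/2\le i-e/2.
$$
By (D1) and (D2), the defect is at most $4\rho i'+b+2\rho e\le4\rho i+b$.
\end{proof}

The following lemma will allow us to impose congruence conditions.

\begin{lem}\label{mellin}
Let $\Gamma$ be a connected commutative affine algebraic group and $\cS$ a complex on it. Suppose that $H_c^j(\Gamma,\cS\otimes\cL)=0$ for all $j\ge b$ and all multiplicative local systems $\cL$ of rank one. Then the stalks of $\cS$ vanish in degrees $\ge b$.
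\end{lem}

\begin{proof}
For $\mathbf G_a$ this follows from Fourier inversion. For $\mathbf G_m$, let $P$ be the top perverse cohomology sheaf of $\cS$, in degree $n$. It suffices to show $n<b$. If $P$ has a quotient $\cL^{-1}[1]$, then $H_c^{n+1}(\cS\otimes\cL)\ne0$. Otherwise $P$ has positive Euler characteristic by the Grothendieck--Ogg--Shafarevich formula. For all but finitely many $\cL$, the twists of all the perverse constituents of $\cS$ have compactly supported cohomology only in degree $0$, and then $H_c^n(\cS\otimes\cL)\ne0$.

In general, choose a subgroup $\Gamma_1$ isomorphic to $\mathbf G_m$ or $\mathbf G_a$. By induction applied to the direct images of $\cS\otimes\cL$ on $\Gamma/\Gamma_1$, the hypothesis holds on each coset of $\Gamma_1$ for the restrictions of the $\cL$. These restrictions include all the local systems used above. Indeed, $\mathbf G_m$ is a direct factor, and Artin--Schreier sheaves extend by means of the Lang isogeny.
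\end{proof}

Let $\km$ be a non-zero effective divisor on $\bp^1$ disjoint from $U'$, and let $\Gamma=\mathcal O_\km^\times/\mathbf G_m$ be the generalized Jacobian. Let $Y_s^m\subset Y_s$ be the open set of divisors with at most $m$ double points.

\begin{prop}\label{fibre}
Let $P$ be a fibre of the Abel--Jacobi map $Y_s^m\to\Gamma$. For $0\le i<m$ and $j\ge2s-i$, we have $\df_{2s\mathbf r}H_c^j(P,\cZ_s)\le4\rho i+O(1)$.
\end{prop}

\begin{proof}
By (\ref{codim}), proposition \ref{koszul} holds for $Y_s^m$ in these degrees. A multiplicative local system on $\Gamma$ pulls back to some $\cL^{(s)}$. Apply lemma \ref{mellin} to the direct image with compact supports of each $G$-isotypic component of $\cZ_s$ whose defect exceeds the bound.
\end{proof}

\subsection{The bound on the defect}

\begin{proof}[Proof of theorem \ref{defect}]
The defect is always at most $Bg+O(1)$. So we may assume that $g$ is large and $i+l\le cg$, with $c$ as small as we wish. We write $\beta$ for any quantity between $0$ and $B(i+l)+O(1)$. By (\ref{stalk}), (\ref{codim}) and proposition \ref{diagonal},
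$$
H^{-i}(K_z)=H_c^{2g-i}(\Omega^\circ,\mu^\Delta).
$$
We follow an irreducible $\kg$-constituent of this group through two fibrations.

Let $F_b$ be the part of $\dv\phi$ formed by the zeros which are neither simple nor double. Stratify $\Omega^\circ$ by $\deg F_b$. The codimension of a stratum is at least $\frac12\deg F_b$, so only the strata with $\deg F_b\le2i$ contribute. Fibre such a stratum by recording $F_b$ and the restriction of $\phi$ to $(\rho+1)(F_b+\Sigma)$. The base has dimension $\beta$. By the Leray spectral sequence, our constituent occurs in $H_c^j(P_1,\mu^\Delta)$ for some fibre $P_1$ and some $j\ge2g-\beta$.

The fibre $P_1$ is open in an affine space. On it, (\ref{factor}) reads $\mu^\Delta=Q\otimes\cM$. Here $Q$ is a constant complex whose cohomological degrees and degrees in $\mathbf N^k$ are at most $\beta$, and $\cM$ is the product of the factors at the simple and double zeros. The complex $\cM$ is normalized perverse, since $P_1$ maps smoothly to the product of the $T_x$ over the double zeros. Passing to perverse cohomology sheaves, on which $\kg$ acts, we may assume that $Q$ is a graded vector space.

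Filter $Q\otimes\cM$ by the largest perverse subobjects supported where $\phi$ has at least $n$ double zeros. This filtration is $\kg$-stable. By (\ref{codim}), only the graded pieces with $n\le\beta$ contribute. Let $\mathcal K_x$ be the kernel of $\mu_x\to\cZ_2$ at a double zero. Locally, the $n$-th graded piece is the direct sum, over the sets $I$ of $n$ double zeros, of
$$
Q\otimes\bigotimes_{x\in I}\mathcal K_x\otimes\bigotimes_{x\notin I\text{ double}}\cZ_2\otimes\bigotimes_{x\text{ simple}}\cA .
$$
It is thus the direct image of a complex $\mathcal N$ on the space of pairs $(\phi,I)$, which is finite over $P_1$. There is no non-zero morphism between the summands for different $I$, because $\mathcal K_x$ is supported on the discriminant and $\cZ_2$ has no subobject supported there. So the action of $\kg$ lifts to $\mathcal N$.

Fibre this space by recording $I$ and the restriction of $\phi$ to $(2\rho+2)I$. The base again has dimension $\beta$. So our constituent occurs in $H_c^j(P_2,\mathcal N)$ for some fibre $P_2$ and some $j\ge2g-\beta$. The remaining zeros of $\phi$ form a divisor of degree $s=g-1-\beta$. This identifies $P_2$ with a fibre of $Y_s^m\to\Gamma$, where $U'$ is the complement of $F_b$ and $I$ in $U$, and $m\ge g/(8\rho^3)-\beta$. On $P_2$ we have $\mathcal N=Q'\otimes\cZ_s$, where $Q'$ is a constant complex whose cohomological degrees and degrees in $\mathbf N^k$ are at most $\beta$.

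As a graded vector space, $H_c^j(P_2,\mathcal N)$ is therefore a sum of spaces $H^e(Q')\otimes H_c^{j'}(P_2,\cZ_s)$ with $j'\ge2s-\beta$. If $c$ is small enough, proposition \ref{fibre} applies, and the second factor has defect at most $\beta$ at level $2s\mathbf r$. Since $0\le M_j-2sr_j\le\beta$, property (D2) gives $\df_{\mathbf M}H_c^j(P_2,\mathcal N)\le\beta$. By (D1), our constituent has defect at most $\beta$. This finishes the proof.
\end{proof}

\end{document}
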